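\documentclass[reqno,11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,mathrsfs}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\FM}{\mathbf M}
\newcommand{\FP}{\mathbf P}
\newcommand{\FI}{\mathbf I}
\newcommand{\CC}{\mathcal C}
\newcommand{\SE}{\mathscr E}
\newcommand{\SL}{\mathscr L}
\newcommand{\ST}{\mathscr T}
\newcommand{\pa}{\partial}
\newcommand{\vps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ap}{\mathrm{app}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title[Non-uniqueness of the compressible Euler limit]{Non-uniqueness for one-dimensional gas dynamics and for the hydrodynamic limit of the Landau equation}
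\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the compressible Euler limit of the Landau equation with Coulomb collisions is not determined by the limit of the initial data. For every $\alpha<1$ we construct a planar state, arbitrarily close to a constant in $C^\alpha$, and two families of solutions of the Landau equation whose data converge uniformly to the corresponding local Maxwellian. As the Knudsen number vanishes, the two families converge uniformly to two different solutions of the Euler equations. The main step is a non-uniqueness theorem for the one-dimensional Euler equations of a monatomic gas. The two solutions are of class $C^\alpha$, have neither shocks nor vacuum, conserve energy and entropy, and are limits of smooth solutions. The range $\alpha<1$ is sharp. The mechanism is a parametric resonance of sound waves trapped by an entropy profile, which carries a sign from infinite frequency to a finite one.
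\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Hilbert's sixth problem includes the derivation of gas dynamics from kinetic theory. For smooth flows, the Hilbert expansion provides such a derivation. For rough flows the Euler equations need an admissibility criterion, and one hopes that kinetic theory supplies it: the physical solution should be the one reached as the Knudsen number $\vps$ tends to zero.

We study this question for planar solutions of the Landau equation
\begin{equation}\label{LE}
\pa_tF^\vps+v_1\pa_xF^\vps=\frac1\vps\CC(F^\vps,F^\vps),\qquad x\in\T=\R/10\mathbb Z,\quad v\in\R^3,
\end{equation}
with the Coulomb collision operator
\[
\CC(G,H)=\nabla_v\cdot\int_{\R^3}\phi(v-v')\big[G(v')\nabla H(v)-H(v)\nabla G(v')\big]dv',\qquad
\phi(z)=\frac1{|z|}\Big(\FI-\frac{z\otimes z}{|z|^2}\Big).
\]
The value of the period plays no role. Our purpose is to show that the limit $\vps\to0$ does not select a solution of the Euler equations. Selection fails already for one-dimensional, continuous flows of small amplitude.

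\subsection{Hilbert expansion}
For $U=(\rho,u,T)$ let
\[
\FM_U(v)=\frac{\rho}{(2\pi T)^{3/2}}\exp\Big(-\frac{|v-(u,0,0)|^2}{2T}\Big),
\]
and put $\CC_s(G,H)=\CC(G,H)+\CC(H,G)$. Inserting $F^\vps=\sum\vps^nF_n$ in \eqref{LE} gives $F_0=\FM_U$ and
\begin{equation}\label{hier}
\CC_s(F_0,F_{n+1})=(\pa_t+v_1\pa_x)F_n-\sum_{i+j=n+1,\ i,j\ge1}\CC(F_i,F_j),\qquad n\ge0.
\end{equation}
The solvability condition for $n=0$ is the Euler system
\begin{equation}\label{euler}
\begin{aligned}
\pa_t\rho+\pa_x(\rho u)&=0,\\
\pa_t(\rho u)+\pa_x(\rho u^2+\rho T)&=0,\\
\pa_t[\rho(3T+u^2)]+\pa_x[\rho u(5T+u^2)]&=0.
\end{aligned}
\end{equation}
We work near the constant state $\bar U=(1,0,\frac35)$, whose sound speed is $1$.

\subsection{Notations}
We write $(\cdot,\cdot)$ and $|\cdot|_2$ for the inner product and the norm of $L^2(\R^3_v)$. With $\langle v\rangle=(1+|v|^2)^{1/2}$, set
\[
|g|_*=|\langle v\rangle^{-1/2}g|_2,\qquad
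|g|_D=|\langle v\rangle^{-3/2}\nabla_vg|_2+|\langle v\rangle^{-3/2}v\times\nabla_vg|_2+|g|_*.
\]
The $L^2_x$ norms of $|g|_2$ and $|g|_D$ are $\|g\|$ and $\|g\|_D$. For a Maxwellian $\FM$ let
\[
\Gamma_\FM(f,g)=\FM^{-1/2}\CC(\FM^{1/2}f,\FM^{1/2}g),\qquad
\mathcal L_\FM g=-\FM^{-1/2}\CC_s(\FM,\FM^{1/2}g).
\]
The orthogonal projection onto the null space of $\mathcal L_\FM$ is $\FP_\FM$. We fix the global Maxwellian $\mu=\FM_{(1,0,3/5-2\eta_0)}$, where $\eta_0$ is a small absolute constant chosen in Lemma \ref{lem-kin}.

A \emph{strong solution} of \eqref{LE} on $[0,\tau]$ is a solution $F=\mu^{1/2}g$ with $g\in C([0,\tau];H^1_xL^2_v)$ and $\|g\|_D+\|\pa_xg\|_D\in L^2(0,\tau)$.

Finally, $\chi$ is a fixed smooth nondecreasing function with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$.

\subsection{Solutions of fluid equations}
We construct solutions of \eqref{euler} in a Lagrangian coordinate $y\in\R$. Write the pressure as $\frac35+p$, and set
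\[
q(p)=1-\big(1+\tfrac53p\big)^{-3/5}=p+\sum_{r\ge2}q_rp^r,\qquad q_2=-\tfrac43,\qquad c(p)=q'(p)^{-1/2}.
\]
For a given impedance $Z(y)>0$, consider the following system for $W=(p,u)$:
\begin{equation}\label{lag}
\SE(W):=\big(\pa_yp+Z\pa_tu,\ \pa_yu+Z^{-1}\pa_tq(p)\big)=0.
\end{equation}

\begin{proposition}\label{prop-lag}
Let $W$ be a smooth solution of \eqref{lag}. Assume that $W$ and $Z-1$ are smooth, small in $L^\infty$, and supported in $|y|\le3$. Define $X$ by $\pa_yX=Z^{-1}(1-q(p))$ and $X=y$ for $y\ge3$. Then
\begin{equation}\label{toeuler}
\rho=\frac{Z^2}{1-q(p)},\qquad u,\qquad T=\frac{3/5+p}{\rho},
\end{equation}
regarded as functions of $t$ and $x=X(t,y)$, solve \eqref{euler}. They equal $\bar U$ for $|x|\ge4$, and so define a solution on $\T$.
\end{proposition}

\begin{proof}
The second equation of \eqref{lag} gives $\pa_tX=u$. Mass is conserved because $\rho\,\pa_yX=Z$ does not depend on $t$. The first equation is then the momentum balance. Finally $T\rho^{-2/3}=\frac35Z^{-10/3}$ is constant along particle paths, which gives the energy equation.
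\end{proof}

\subsection{Main results}
The first result concerns the fluid equations alone.

\begin{theorem}[Non-uniqueness for the Euler system]\label{thm1}
Let $0<\alpha<1$ and $\eta>0$. There exist $\tau>0$ and two weak solutions $U^+,U^-$ of \eqref{euler} with
\[
\|U^\pm-\bar U\|_{C^\alpha([0,\tau]\times\T)}\le\eta
\]
and with the following properties.
\begin{itemize}
\item[(i)] $U^+(0)=U^-(0)=:U_0$, but $U^+(t)\ne U^-(t)$ along a sequence of times $t\downarrow0$.
\item[(ii)] Each of $U^\pm$ is the limit in $C^\alpha([0,\tau]\times\T)$ of $C^\infty$ solutions of \eqref{euler}.
\item[(iii)] The initial velocity and pressure are Lipschitz, and the initial density is locally Lipschitz outside one point. For $t>0$ one has $\|\pa_x(u^\pm,\rho^\pm T^\pm)(t)\|_{L^\infty}\le C/t$.
\end{itemize}
\end{theorem}

By (ii), both solutions satisfy every entropy identity
\[
\pa_t(\rho\,\Psi(S))+\pa_x(\rho u\,\Psi(S))=0,\qquad S=\log(T^{3/2}/\rho),\quad\Psi\in C^1.
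\]
The second result shows that both are reached from the kinetic level.

\begin{theorem}[Non-uniqueness of the hydrodynamic limit]\label{thm2}
Let $U^\pm$ be given by Theorem \ref{thm1} with $\eta<\eta_0$. For all small $\vps>0$ there are smooth positive data $F_0^{\vps,\pm}$ for which \eqref{LE} has unique strong solutions $F^{\vps,\pm}\ge0$ on $[0,\tau]$, and
\[
\lim_{\vps\to0}\ \sup_{[0,\tau]\times\T}\big|\mu^{-1/2}\big(F^{\vps,\pm}-\FM_{U^\pm}\big)\big|_2=0.
\]
In particular both families of data converge to the same local Maxwellian $\FM_{U_0}$. Alternating between them gives a family whose data converge and whose solutions have no limit.
\end{theorem}

\begin{remark}
The range $\alpha<1$ is sharp. A Lipschitz datum generates a Lipschitz solution for a short time. That solution is unique among bounded entropy solutions with density and temperature bounded below \cite{Daf,DiP}.
\end{remark}

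\begin{remark}
The convergence in Theorem \ref{thm2} implies that the relative entropy tends to zero, so the data are well prepared in the usual sense. They do depend on $\vps$, and we obtain no rate. We do not decide what happens for the fixed datum $F_0^\vps=\FM_{U_0}$.
\end{remark}

\begin{remark}
By Theorem \ref{thm1}(ii), the diagonal argument of Section \ref{sec-last} applies to any approximation of \eqref{euler} that converges for all smooth solutions of small amplitude. The hard sphere Boltzmann equation is an example \cite{Caf,GJJ}.
\end{remark}

\subsection{Literature}
The Euler limit of the Boltzmann equation for smooth flows was established by Nishida \cite{Nis} and Caflisch \cite{Caf}, and refined by Guo--Jang--Jiang \cite{GJJ}. For Coulomb collisions it is due to Lei--Liu--Xiao--Zhao \cite{LLXZ}, whose paper is our starting point, and to Duan--Yang--Yu \cite{DYY}. Beyond smooth flows, convergence is known for the Boltzmann equation near weak Riemann solutions \cite{HWWY,CKK}, and weak shock profiles exist for the Landau equation \cite{ABN}. In these results the limit belongs to a class in which the Euler solution is unique.

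In one space dimension, entropy solutions of small total variation are unique, and they are limits of artificial viscosity approximations \cite{BB,BDL}. Whether uniqueness persists for bounded entropy solutions is a long-standing question. In several dimensions, convex integration gives non-unique admissible solutions of the isentropic system \cite{DLS,CDK}, including H\"older continuous ones with a small exponent \cite{GK}. These constructions do not show that the solutions are limits of smooth, viscous or kinetic solutions. In one dimension, Chen--Vasseur--Yu \cite{CVY} used convex integration to obtain non-unique continuous solutions for a class of $2\times2$ systems. Vishik \cite{Vis} derived non-uniqueness from an instability for the incompressible Euler equations with a force. We know of no earlier example of non-uniqueness for continuous solutions of \eqref{euler}, or for strong compressible Euler limits of a kinetic equation.

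Several ideas in the proof have a history. Passing a solution from one frequency to the next in shorter and shorter times is the method of Pli\'s \cite{Pl}; see \cite{CJS} for linear hyperbolic equations. Trapping by oscillating coefficients goes back to von Neumann--Wigner \cite{vNW}, and was used for strings with H\"older density by Castro--Zuazua \cite{CZ}. Resonances between sound and entropy waves were studied by Majda--Rosales \cite{MR}. Joly--M\'etivier--Rauch \cite{JMR} showed that resonances can amplify the variation in $3\times3$ systems. Temple--Young \cite{TY} evolve the Euler equations in the material coordinate to construct periodic sound waves. Two solutions of the form ``common part $\pm$ perturbation'' appear in Golovkin's work on forced equations \cite{Gol}. In our problem there is no force, and no time-dependent coefficient can be prescribed. Their role has to be played by the initial datum.

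\subsection{Strategies and ideas}
We choose $Z$ equal to $1$ for $y<0$ and oscillating as $y\downarrow0$. The oscillations act as Bragg mirrors. They trap a standing sound wave of frequency $\om_n=e^{An}$ near $y=e^{-8n}$. We call these waves \emph{signals}.

Sound waves of frequencies $2\om_n$ and $\om_n+\om_{n+1}$, which we call \emph{pumps}, arrive from the left at times $t\approx e^{-n}$. Through the quadratic term of $q$, they create the signal $n$ from the signal $n+1$, amplify it, and extinguish the signal $n+1$. A signal of finite frequency thus emerges from zero data.

Three points make this work.
\begin{itemize}
\item The pumps need gradients of size $1/t$ where they act, and a free wave with such a gradient would form a shock. Further mirrors concentrate the pumps near the signals. Their gradients in $y<0$ are then small.
\item Reversing the sign of all signals reverses the odd combinations of the frequencies $\om_n$ and preserves the even ones. We trap every odd combination up to a high order. The two approximate solutions then coincide in $y<0$, so one set of incoming waves drives both.
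\item We prescribe the signals and solve for the pumps. This gives an expansion whose residual vanishes at $t=0$ to any fixed order. The constant in the gradient bound $C_*/t$ does not depend on that order. A weighted energy estimate therefore produces exact solutions.
\end{itemize}

We carry out the construction with finitely many frequencies, so that all solutions are smooth, and then pass to the limit. On the kinetic side we need the Euler limit for smooth flows of small amplitude with arbitrarily large gradients. We obtain it from the device of \cite{LLXZ}, which couples energy estimates around a local and a global Maxwellian.

Section \ref{sec2} collects the linear estimates. Theorem \ref{thm1} is proved in Section \ref{sec3}, and Theorem \ref{thm2} in Section \ref{sec4}.

\section{Preliminaries}\label{sec2}

\subsection{The collision operator}
The following known facts are used only in Section \ref{sec4}.

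\begin{lemma}\label{lem-coll}
Let $\FM=\FM_U$ with $|U-\bar U|\le\frac1{10}$. There are absolute constants $\delta,C>0$ such that:
\begin{itemize}
\item[(i)] $(\mathcal L_\FM g,g)\ge\delta|(\FI-\FP_\FM)g|_D^2$ and $(\Gamma_\FM(\FM^{1/2},g),g)\le-\delta|g|_D^2+C|g|_2^2$.
\item[(ii)] $|(\Gamma_\FM(g_1,g_2),g_3)|\le C|g_1|_*|g_2|_D|g_3|_D$.
\item[(iii)] Let $U$ and $G$ depend smoothly on $(t,x)$ in a compact set. Suppose that $G$ is orthogonal to $1,v,|v|^2$, and that $G$ and all its derivatives are $O(\FM^\gamma)$ for every $\gamma<1$. Then $\CC_s(\FM,H)=G$ has a solution $H$ with the same properties.
\end{itemize}
\end{lemma}

For the standard Maxwellian, (i) is in \cite{Guo} and (ii) is in \cite{SZ}. Part (iii) follows from the weighted coercivity estimates of \cite{SG}; see also \cite[Lemmas 2.3 and 4.1]{LLXZ}. The general case follows by a translation and a dilation in $v$, which change the norms into equivalent ones.

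\subsection{The stratified medium}\label{sec-medium}
Fix an integer $A\ge100$ with $A(1-\alpha)\ge13$. We shall choose an integer $N\ge A$, and then a large integer $n_0$. Let $J>n_0$ be arbitrary, and set
\[
t_n=e^{-n},\quad \ell_n=t_n^8,\quad \om_n=t_n^{-A},\quad a_n=t_n^{A-1},\quad \tau=t_{n_0},\quad K=4N.
\]
Until the end of Section \ref{sec3}, the constants in $\lesssim$, $\approx$ and $O(\cdot)$ may depend on $A$ and $N$, but not on $n_0$, $J$ or $n$. The symbol $o(1)$ denotes a quantity that tends to zero as $n_0\to\infty$, uniformly in $J$ and $n\ge n_0$.

Let $\Lambda$ be the set of positive numbers
\[
\la=j\om_n+j'\om_{n+1},\qquad n_0\le n<J,\quad j,j'\in\mathbb Z,\quad |j|+|j'|\le2N+2.
\]
Since $e$ is transcendental, the $\om_n$ are rationally independent. An integer combination $\sum j_n\om_n$ is called \emph{even} or \emph{odd} according to the parity of $\sum j_n$. Its \emph{level} is the least $n$ with $j_n\ne0$. The \emph{signal} frequencies are the $\om_n$. The \emph{pump} frequencies are the $\om_n+\om_j$ with $|n-j|\le1$. Here and below these indices range over $[n_0,J]$.

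The set $\Lambda$ lies in a finite union, depending only on $A$ and $N$, of geometric progressions of ratio $e^A$. Hence
\begin{equation}\label{sep}
\la\approx\om_n\ \text{ if $\la$ has level $n$},\qquad |\la-\nu|\gtrsim\max(\la,\nu)\ \text{ for distinct }\la,\nu\in\Lambda.
\end{equation}

The left and right mirrors of level $n$ are built from
\[
k_n^-(y)=\frac1y\,\chi\Big(\frac y{t_n^{12}}\Big)\Big[1-\chi\Big(\frac y{\ell_{n+2}}\Big)\Big],\qquad
k_n^+(y)=\frac1y\,\chi\Big(\frac y{\ell_n}\Big)\Big[1-\chi\Big(\frac y{t_n^4}\Big)\Big].
\]
For $\la\in\Lambda$ of level $n$ define
\[
\kappa_\la=\begin{cases}
K(k_n^--k_n^+)&\text{for a signal},\\
K(k_n^-+k_n^+)&\text{for any other odd }\la,\\
k_n^--Kk_n^+&\text{for a pump},\\
0&\text{for any other even }\la,
\end{cases}
\qquad \varphi_\la(y)=\exp\int_{\ell_n}^y\kappa_\la .
\]
The impedance is
\begin{equation}\label{Z}
Z=e^{2\zeta},\qquad \zeta(y)=-\sum_{\nu\in\Lambda}\frac{\kappa_\nu(y)}\nu\sin2\nu y.
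\end{equation}
A term of level $n$ is supported in $[t_n^{12},2t_n^4]$. Its $C^\alpha$ norm is $O(t_n^{A(1-\alpha)-12})=O(t_n)$. So $\|\zeta\|_{C^\alpha}\lesssim\tau$, and $\zeta$ converges in $C^\alpha$ as $J\to\infty$ to a function that is smooth outside $y=0$.

For $\la$ of level $n$ and $0\le y\le1$, define the weight
\[
d_\la(y)=\begin{cases}
\max\{t_n^4,\ \min(y/\ell_n,\ \ell_n/y)\}&\text{if $\la$ is odd},\\
\max\{t_n^4,\ \min(1,\ \ell_n/y)\}&\text{if $\la$ is even}.
\end{cases}
\]
For $\la=0$ we use the even weight of the level under consideration, and $\kappa_0=0$. Weights of equal parity and neighbouring levels are comparable, and $\int_0^1d_\la^2\,dy\lesssim\ell_n$. When $\la$ is clear we write $[G]_k=\sup_{[0,1]}|G|/d_\la^k$.

Directly from the definitions, $\varphi_\la$ has the following size:
\begin{equation}\label{phi}
\begin{array}{c|c|c}
&y\le\ell_n&y\ge\ell_n\\ \hline
\text{signal}&\varphi_\la\approx d_\la^K&\varphi_\la\approx d_\la^K\\
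\text{other odd}&\varphi_\la\approx d_\la^K&\varphi_\la\approx d_\la^{-K}\\
\text{pump}&\varphi_\la\approx\max(t_n^4,y/\ell_n)&\varphi_\la\approx d_\la^K
\end{array}
\end{equation}
For signals and pumps we also have bounds that do not depend on $N$:
\begin{equation}\label{plateau}
0<\varphi_\la\le1,\qquad \varphi_\la=1\ \text{ on }[2\ell_{n+2},\ell_n],\qquad \int_0^1\varphi_\la^2\,dy\le8\ell_n.
\end{equation}

\subsection{Time-harmonic waves}
The linearization of \eqref{lag} at frequency $\la$ is
\[
\SL_\la(p,u)=\big(p'+i\la Zu,\ u'+i\la Z^{-1}p\big),\qquad0\le y\le1.
\]

\begin{lemma}\label{lem-ode}
Let $\la\in\Lambda\cup\{0\}$ have level $n$, and let $n_0$ be large. There are a linear operator $\ST_\la$ and a linear functional $\gamma_\la$, with $\gamma_\la=0$ unless $\la$ is a signal, such that
\begin{equation}\label{T}
\SL_\la\ST_\la G=G\ \text{ if }\gamma_\la(G)=0,\qquad [\ST_\la G]_{k-2}\lesssim t_n^4[G]_k\quad(2\le k\le K).
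\end{equation}
For a signal,
\begin{equation}\label{gamma}
\gamma_\la(G)=\int_0^1\varphi_\la\,(G_1\sin\la y-iG_2\cos\la y)\,dy+o(1)\,\ell_n[G]_0.
\end{equation}
For a signal or a pump there is a function $\Phi_\la=(\Phi_{\la,1},\Phi_{\la,2})$ with
\begin{equation}\label{Phi}
\big[\Phi_\la-\varphi_\la(\cos\la y,-i\sin\la y)\big]_K=o(1).
\end{equation}
For a signal, $[\SL_\la\Phi_\la]_K\lesssim t_n$. For a pump, $\SL_\la\Phi_\la=0$ and $|\Phi_\la(0)|\lesssim t_n^4$.
\end{lemma}

\begin{proof}
For $\la=0$ take $\ST_0G=-\int_y^1G$, which is estimated as in Step 2. Let now $\la>0$.

\smallskip
\noindent\underline{\it Step 1. Removal of the non-resonant terms.}
Write
\[
p=e^\zeta(V_1\cos\la y+V_2\sin\la y),\qquad u=ie^{-\zeta}(-V_1\sin\la y+V_2\cos\la y).
\]
Then $\SL_\la(p,u)=G$ becomes $V'=-\zeta'\mathsf RV+\tilde G$, where
\[
\mathsf R=\begin{pmatrix}\cos2\la y&\sin2\la y\\ \sin2\la y&-\cos2\la y\end{pmatrix},\qquad
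\tilde G=\begin{pmatrix}e^{-\zeta}G_1\cos\la y+ie^\zeta G_2\sin\la y\\ e^{-\zeta}G_1\sin\la y-ie^\zeta G_2\cos\la y\end{pmatrix}.
\]
By \eqref{Z}, $-\zeta'\mathsf R$ is a sum of constant matrices multiplied by $\kappa_\nu e^{i\xi y}$ or by $\nu^{-1}\kappa_\nu'e^{i\xi y}$, with $\xi=\pm2\la\pm2\nu$. The terms with $\xi=0$ add up to $\kappa_\la\Sigma+O(|\kappa_\la'|/\la)$, where $\Sigma=\operatorname{diag}(1,-1)$. Let $\Theta$ be the sum of the other terms, each divided by its $i\xi$, and define $B_0$ by
\[
-\zeta'\mathsf R=\kappa_\la\Sigma+\Theta'+B_0.
\]
At a given $y$ only $O(\log(2/y))$ frequencies $\nu$ contribute. They satisfy $\nu\gtrsim y^{-A/12}\ge y^{-8}$ and $|\pa_y^j\kappa_\nu|\lesssim y^{-1-j}$. By \eqref{sep}, each nonzero $\xi$ satisfies $|\xi|\gtrsim\max(\la,y^{-8})$. Therefore
\[
|B_0|+(1+|\zeta'|+|\kappa_\la|)|\Theta|\lesssim\frac{y^{-3}}{\max(\la,y^{-8})}\lesssim\la^{-1/2}\lesssim t_n^{50}.
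\]
With $V=(\FI+\Theta)Y$ and $H=(\FI+\Theta)^{-1}\tilde G$, the equation becomes
\begin{equation}\label{Y}
Y'=\kappa_\la\Sigma Y+BY+H,\qquad |B|\lesssim t_n^{50}.
\end{equation}

\noindent\underline{\it Step 2. The diagonal system.}
We drop the subscript $\la$. For a signal put
\[
\gamma^0(H)=\int_0^1\varphi H_2\,dy,\qquad \hat H_2=H_2-\gamma^0(H)\frac{\varphi}{\int_0^1\varphi^2}.
\]
Then $|\gamma^0(H)|\lesssim\ell_n[H]_0$ and $[\hat H_2-H_2]_K\lesssim[H]_0$. In the other cases put $\gamma^0=0$ and $\hat H_2=H_2$. Define $Y=\ST^0H$ by
\begin{align*}
Y_1&=\varphi\int_{\ell_n}^y\frac{H_1}\varphi,& Y_2&=-\frac1\varphi\int_y^1\varphi\hat H_2&&\text{for signals and pumps},\\
Y_1&=-\varphi\int_y^1\frac{H_1}\varphi,& Y_2&=\frac1\varphi\int_0^y\varphi H_2&&\text{for other odd }\la,\\
Y_1&=-\int_y^1H_1,& Y_2&=-\int_y^1H_2&&\text{for other even }\la.
\end{align*}
In all cases $Y'=\kappa\Sigma Y+(H_1,\hat H_2)$. For a signal we also have $Y_2=\varphi^{-1}\int_0^y\varphi\hat H_2$, and we use this form when $y\le\ell_n$.

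The weight $d$ is monotone on each side of $\ell_n$. Together with \eqref{phi}, this shows that each kernel above is bounded, on its range of integration, by
\[
Ct_n^{-4}\big(d(y)/d(y')\big)^k\qquad\text{for every }0\le k\le K.
\]
The factor $t_n^{-4}$ is needed only for the component $Y_2$ of a pump, when $y<\ell_n$. Since $\int d^2\lesssim t_n^8$, we get
\[
[\ST^0H]_k\lesssim t_n^{-4}[H]_k,\qquad [\ST^0H]_{k-2}\lesssim t_n^4[H]_k .
\]

\noindent\underline{\it Step 3. The full system.}
The operator $\ST^0B$ has norm $O(t_n^{46})$ for each of the norms $[\cdot]_k$. Put
\[
Y=(\FI-\ST^0B)^{-1}\ST^0H,\qquad\gamma_\la(G)=\gamma^0(H+BY).
\]
Then $Y$ solves \eqref{Y} if $\gamma_\la(G)=0$. Returning to $(p,u)$ defines $\ST_\la$ and gives \eqref{T} and \eqref{gamma}.

Let $\Phi_\la$ correspond to $Y=(\FI-\ST^0B)^{-1}(\varphi,0)$. Then $[Y-(\varphi,0)]_K\lesssim t_n^{46}$, which gives \eqref{Phi}. For a pump, $Y$ solves \eqref{Y} with $H=0$, and $|Y(0)|\lesssim t_n^4$ by \eqref{phi}. For a signal, $Y$ solves \eqref{Y} with $H=-\gamma^0(BY)(0,\varphi)/\int\varphi^2$, and $[H]_K\lesssim t_n^{50}$.
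\end{proof}

For negative frequencies all these objects are defined by complex conjugation.

\section{Non-uniqueness for the Euler system}\label{sec3}

\subsection{The coefficients}
We first prescribe the signals. Let $\vartheta(t)=\min\{J,\max(n_0,-\log t)\}$ for $t>0$, and $\vartheta(t)=J$ for $t\le0$. Fix $b\in C_c^\infty(-\frac34,\frac34)$ with $b=1$ on $[-\frac58,\frac58]$. Fix also $\psi\in C_c^\infty(-\frac58,\frac58)$ whose integer translates add up to $1$. Put
\[
b_n(t)=a_nb(\vartheta(t)-n),\qquad\psi_n(t)=\psi(\vartheta(t)-n),\qquad I_n=\{t:|\vartheta(t)-n|\le\tfrac34\}.
\]
The functions $b_n,\psi_n$ are smooth on $\R$, because $b,\psi$ are constant near each integer. We have $b_n=a_n$ on the support of $\psi_n$. Each time belongs to at most two of the $I_n$, and these are consecutive.

We work with real trigonometric sums $V=\sum_\la V_\la(t,y)e^{i\la t}$, whose frequencies are integer combinations of the $\om_n$. On such sums $\pa_t=\pa+\mathrm D$, where $\pa$ differentiates the coefficients in $t$ and $\mathrm D$ multiplies $V_\la$ by $i\la$. The operators $\SL$ and $\ST$ act on $V_\la$ as $\SL_\la$ and $\ST_\la$.

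On $0\le y\le1$ we seek $W=\sum_{k=0}^NW^{(k)}$, where $W^{(k)}=(p^{(k)},u^{(k)})$ has the form
\begin{equation}\label{ansatz}
\begin{aligned}
W^{(k)}&=\tilde W^{(k)}+2\operatorname{Re}\sum_{n\le j\le n+1}P^{(k)}_{nj}(t)\,\Phi_{\om_n+\om_j}\,e^{i(\om_n+\om_j)t},\\
\tilde W^{(0)}&=2\operatorname{Re}\sum_nb_n(t)\,\Phi_{\om_n}e^{i\om_nt},\qquad \tilde W^{(k)}=\ST G^{(k)}\quad(k\ge1).
\end{aligned}
\end{equation}
We put $P^{(k)}_{jn}=P^{(k)}_{nj}$ and $P^{(N)}=0$. The sources are
\begin{align*}
G^{(k)}&=-\Big(Z\pa u^{(k-1)},\ Z^{-1}\big(\pa p^{(k-1)}+\mathrm DQ^{(k)}+\pa Q^{(k-1)}\big)\Big)-\mathbf 1_{k=1}\SL\tilde W^{(0)},\\
Q^{(k)}&=\sum_{r\ge2}q_r\sum_{k_1+\dots+k_r=k+1-r}p^{(k_1)}\cdots p^{(k_r)},\qquad Q^{(0)}=0.
\end{align*}
Note that $G^{(k)}$ depends only on $W^{(0)},\dots,W^{(k-1)}$.

\begin{lemma}\label{lem-coef}
For large $n_0$, the pump amplitudes can be chosen so that $\SL W^{(k)}=G^{(k)}$ for $1\le k\le N$, and
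\begin{equation}\label{coef}
|\pa^jP^{(k)}|+[\pa^jW^{(k)}_\la]_{K-2k}\lesssim_j a_nt_n^{3k-j},\qquad t\in I_n,\quad 0\le k\le N,\quad j\ge0.
\end{equation}
Moreover $|P^{(0)}|\le C(A)a_n$ on $I_n$, where $C(A)$ does not depend on $N$.
\end{lemma}

\begin{proof}
We argue by induction on $k$, and carry along the following property:
\begin{quote}
If the coefficient of the frequency $\sum j_i\om_i$ in $W^{(k)}$ or $G^{(k)}$ is not identically zero, then $\sum|j_i|\le2k+2$, and the coefficient is supported in $I_i$ whenever $j_i\ne0$.
\end{quote}
This property is preserved by the products in $Q^{(k)}$. It implies that all frequencies lie in $\Lambda\cup(-\Lambda)\cup\{0\}$.

\smallskip
\noindent\underline{\it Step 1. The sources.}
If \eqref{coef} holds up to order $k-1$, then
\begin{equation}\label{source}
[\pa^jG^{(k)}_\la]_{K-2k+2}\lesssim_j a_nt_n^{3k-4-j},\qquad t\in I_n.
\end{equation}
This is clear for the linear terms. A monomial of degree $r$ in $\mathrm DQ^{(k)}$ has size
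\[
\om_na_n^rt_n^{3(k+1-r)}\le a_nt_n^{3k-4},
\]
because $\om_na_n=t_n^{-1}$ and $a_n\le t_n^3$. The terms of $\pa Q^{(k-1)}$ are smaller. The weights are correct for two reasons: a product of odd frequency has a factor of odd frequency, and the odd weight is at most the even one.

By \eqref{T}, $\tilde W^{(k)}$ satisfies \eqref{coef}. For $k=0$ this follows from \eqref{phi} and \eqref{Phi}.

\smallskip
\noindent\underline{\it Step 2. The solvability conditions.}
For $k<N$ we choose $P^{(k)}$ so that $\gamma_{\om_n}(G^{(k+1)}_{\om_n})=0$ for all $n$. The amplitudes $P^{(k)}$ enter the odd coefficients of $G^{(k+1)}$ only through the quadratic part of $\mathrm DQ^{(k+1)}$, where they multiply $\tilde W^{(0)}$. So the conditions read
\begin{equation}\label{solv}
\sum_{|j-n|\le1}\beta_{nj}b_jP^{(k)}_{nj}=-r_n,\qquad
\beta_{nj}=\gamma_{\om_n}\Big(0,\ \tfrac83i\om_nZ^{-1}\Phi_{\om_n+\om_j,1}\overline{\Phi_{\om_j,1}}\Big).
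\end{equation}
Here $r_n(t)$ is the value of $\gamma_{\om_n}(G^{(k+1)}_{\om_n})$ when $P^{(k)}=0$. It is supported in $I_n$. By \eqref{gamma} and \eqref{source},
\[
|\pa^jr_n|\lesssim_j\ell_na_nt_n^{3k-1-j}.
\]
We use \eqref{gamma}, \eqref{Phi} and the identity
\[
4\cos\theta\cos\theta'\cos(\theta+\theta')=1+\cos2\theta+\cos2\theta'+\cos2(\theta+\theta').
\]
After one integration by parts in the oscillating terms, we find
\[
\beta_{nj}=\tfrac23\om_n\int_0^1\varphi_{\om_n}\varphi_{\om_j}\varphi_{\om_n+\om_j}\,dy+o(1)\om_n\ell_n .
\]
By \eqref{plateau}, $|\beta_{nj}|/(\om_n\ell_n)$ lies between two positive absolute constants when $n_0$ is large.

For each index $i$, define a symmetric array $P^{[i]}$ whose only nonzero entries are
\[
P^{[i]}_{ij}=-\frac{\psi_ir_j}{\beta_{ji}a_i}\quad(j=i\pm1),\qquad
P^{[i]}_{ii}=-\frac1{\beta_{ii}a_i}\Big(\psi_ir_i+\sum_{j=i\pm1}\beta_{ij}b_jP^{[i]}_{ij}\Big).
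\]
On the support of $\psi_i$ we have $b_i=a_i$, and $r_n=0$ for $|n-i|\ge2$. So $P^{[i]}$ solves \eqref{solv} with $\psi_ir_n$ in place of $r_n$, and $P^{(k)}=\sum_iP^{[i]}$ solves \eqref{solv}.

The entry $P^{(k)}_{nj}$ is supported in $I_n\cap I_j$. It has size $t_n^{3k-1}/\om_n=a_nt_n^{3k}$, and each time derivative costs $t_n^{-1}$. This closes the induction.

Finally, for $k=0$, \eqref{gamma} and \eqref{Phi} give
\[
r_n=ib_n'\int_0^1\varphi_{\om_n}^2\,dy+o(1)\,\ell_na_n/t_n.
\]
By \eqref{plateau}, the bound on $P^{(0)}$ does not depend on $N$.
\end{proof}

We now turn this expansion into two approximate solutions on the whole line. Choose $t_n^*\in[t_n-2\pi/\om_n,t_n]$ with $\om_nt_n^*\in2\pi\mathbb Z$.

\begin{proposition}\label{prop-app}
For large $n_0$ there are smooth functions $W^\pm_\ap$ on $[-t_J,\tau]\times\R$, supported in $|y|\le2$, and a Lipschitz function $s(t,y)\in[t_J,3\tau]$, with the following properties.
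\begin{itemize}
\item[(a)] $|\pa_t^j\SE(W_\ap^\pm)|\lesssim s^{3N-2A}$ for $j\le2$, and $|\pa_t^jW^\pm_\ap|\lesssim s^{-Aj}$ for $j\le3$.
\item[(b)] For $y>0$ one has $s=t+2t_J$, $|W^\pm_\ap|\lesssim s^{A-1}$ and $|\pa_tW^\pm_\ap|\le C_*/s$. The constant $C_*$ depends only on $A$.
\item[(c)] For $y<0$ one has $|W^\pm_\ap|+|\pa_tW^\pm_\ap|\lesssim\tau^2$ and
\[
s\le t+2t_J,\qquad0\le\pa_ys\le2,\qquad|\pa_ts-c(p^\pm_\ap)\pa_ys|\le s.
\]
\item[(d)] $\|(W^+_\ap-W^-_\ap)(0)\|_{L^\infty}\lesssim t_J$, and $\|(p^+_\ap-p^-_\ap)(t_n^*)\|_{L^2(y>0)}\gtrsim t_n^{A+3}$ for $n_0\le n\le J$.
\end{itemize}
\end{proposition}

\begin{proof}
\noindent\underline{\it Step 1. The half line $y\ge0$.}
For $W=\sum_kW^{(k)}$, Lemma \ref{lem-coef} gives
\[
\SE(W)=\Big(Z\pa u^{(N)},\ Z^{-1}\Big(\pa p^{(N)}+\pa Q^{(N)}+\pa_t\Big[q(p)-p-\sum_{k\le N}Q^{(k)}\Big]\Big)\Big).
\]
By Taylor's formula and \eqref{coef}, the $j$th time derivative of the square bracket is $O(a_n^2t_n^{3N}\om_n^j)$ on $I_n$. Hence
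\begin{equation}\label{resid}
|\pa_t^j\SE(W)|\lesssim_j t_n^{3N-Aj},\qquad t\in I_n.
\end{equation}

Split $W=W_{\rm even}+W_{\rm odd}$ according to the parity of the frequencies, and put
\[
W^\pm=W_{\rm even}\pm W_{\rm odd}.
\]
Reversing the sign of the odd coefficients commutes with products and with $\pa$, $\mathrm D$ and $\SL$. So \eqref{resid} holds for both $W^+$ and $W^-$.

Next multiply all coefficients by $1-\chi(2y)$, and extend them by zero to $y>1$. Multiply each odd coefficient of level $n$ also by $\chi(y/t_n^{12})$. Wherever a cutoff differs from $1$, the corresponding weight is $O(t_n^4)$. Since $K-2k\ge2N$, the coefficient is $O(a_nt_n^{8N})$ there. So \eqref{resid} remains true, and now $W^+=W^-$ near $y=0$.

Put $s=t+2t_J$ for $y\ge0$. On $I_n\cap[-t_J,\tau]$, the ratio $s/t_n$ lies between two positive absolute constants. So (a) and (b) for $y>0$ follow from \eqref{resid} and Lemma \ref{lem-coef}. In particular $|\mathrm DW^{(0)}|\le C(A)/t_n$ by \eqref{plateau} and \eqref{Phi}, and all other terms of $\pa_tW^\pm$ are $o(1)/t_n$. Thus $C_*$ does not depend on $N$.

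At time $t_n^*$ only the signal $n$ is present, and
\[
p^+-p^-=4a_n\varphi_{\om_n}\cos\om_ny+o(1)\,a_nd_{\om_n}.
\]
Its $L^2$ norm is $\gtrsim a_n\ell_n^{1/2}=t_n^{A+3}$. At $t=0$ we have $|W^\pm|\lesssim a_J$. This gives (d) for $y\ge0$.

\smallskip
\noindent\underline{\it Step 2. The half line $y\le0$.}
The functions $W^\pm$ have the same trace at $y=0$. The leading pumps contribute $O(a_nt_n^4)$ to it, by Lemma \ref{lem-ode}. The terms of order $k\ge1$ contribute $O(a_nt_n^3)$. Hence
\begin{equation}\label{trace}
|\pa_t^jW^\pm(t,0)|\lesssim_j t_n^{2-A(j-1)},\qquad t\in I_n.
\end{equation}
Cut off the trace so that it is unchanged on $[-t_J,\tau]$ and supported in $[-2t_J,2\tau]$. This preserves \eqref{trace}.

For $y\le0$ we have $Z=1$. The Riemann invariants $z_\pm=u\pm\int_0^pc^{-1}$ turn \eqref{lag} into
\[
\pa_yz_\pm\pm c(p)^{-1}\pa_tz_\pm=0.
\]
We solve this system for $-1\le y\le0$, with $y$ as evolution variable and the trace as datum. Along characteristics, $z_\pm$ is constant and the derivative of $\pa_tz_\pm$ is $O(|\pa_tz|^2)$. So the solution exists, is smooth, and satisfies $|z|+|\pa_tz|\lesssim\tau^2$. For $t\in[-t_J,\tau]$ it vanishes when $y\le-5\tau$, and we extend it by zero. We use it for both $W^+$ and $W^-$.

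Let $t_-(t,y)\le t$ be the time at which the left-going characteristic through $(t,y)$ meets $y=0$. Put
\[
s=2t_J+\max(t_-,-t_J).
\]
This agrees with Step 1 at $y=0$. We have $\pa_ts=c(p)\pa_ys$ and $\pa_tt_-=1+O(\tau^2)$, which gives (c).

The solution at $(t,y)$ depends only on the trace at times $\ge t_-$. There, by \eqref{trace}, the $j$th derivative of the trace is $O(s^{-A(j-1)})$ for $j\ge1$, with $s=s(t,y)$. For $j\ge2$, the derivative of $\pa_t^jz_\pm$ along characteristics is bounded by $C|\pa_t^jz|$ plus products of at least two factors $|\pa_t^{j_i}z|$, with $1\le j_i<j$ and $\sum j_i=j+1$. Induction on $j$ in the triangle of dependence gives $|\pa_t^jz|\lesssim_j s^{-A(j-1)}$. This proves (a) for $y<0$.

\smallskip
\noindent\underline{\it Step 3. Smoothing.}
The functions obtained so far, and their time derivatives, are Lipschitz in $y$ across $y=0$. Mollify them in $y$. Mollification commutes with the only $y$-derivatives in \eqref{lag}. All other terms converge uniformly, with their time derivatives, as the mollification length tends to zero. For fixed $J$ we have $s\ge t_J>0$. So a small enough length preserves (a)--(d), after adjusting the constants by a factor $2$.
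\end{proof}

\subsection{The remainder}
Time derivatives commute with multiplication by $Z$. Energy estimates that use only time derivatives therefore need no regularity of the medium.

\begin{proposition}\label{prop-rem}
There is $N=N(A)$ such that the following holds for large $n_0$ and all $J>n_0$. System \eqref{lag} has smooth solutions $W^\pm_J=W^\pm_\ap+w^\pm$ on $[0,\tau]\times\R$, supported in $|y|\le3$, with
\begin{equation}\label{rem}
\|w^\pm\|_{W^{1,\infty}([0,\tau]\times\R)}\lesssim\tau^{1/2},\qquad
\int_\R s^{-2A-8}|w^\pm(t)|^2\,dy\lesssim t+t_J .
\end{equation}
\end{proposition}

\begin{proof}
We drop the signs. Starting from $W=W_\ap$ at $t=-t_J$, we solve
\[
\SE(W)=\chi(-3t/t_J)\,\SE(W_\ap).
\]
This is a symmetric hyperbolic system with smooth coefficients and data, and it coincides with \eqref{lag} for $t\ge0$. Its smooth solution continues as long as it stays small and its Lipschitz norm stays bounded.

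Write $w=W-W_\ap=(w_1,w_2)$ and $R=(\chi(-3t/t_J)-1)\SE(W_\ap)$. Then
\begin{equation}\label{weq}
Z\pa_tw_2+\pa_yw_1=R_1,\qquad Z^{-1}\pa_t\big(q(p)-q(p_\ap)\big)+\pa_yw_2=R_2.
\end{equation}
Since $s\approx t_J$ for $t\le0$, we have $|\pa_t^jR|\lesssim s^{3N-2A-2}$ for $j\le2$. We work under the a priori assumption
\begin{equation}\label{boot}
|w|\le s,\qquad|\pa_tw|\le1.
\end{equation}

\noindent\underline{\it Step 1. Local energy inequalities.}
For $j=0,1,2$, the chain rule, \eqref{boot} and Proposition \ref{prop-app}(a) give
\begin{equation}\label{comm}
\big|\pa_t^{j+1}\big(q(p)-q(p_\ap)\big)-q'(p)\pa_t^{j+1}w_1\big|\le C_1(1+|\pa_tp_\ap|)|\pa_t^jw_1|+Cs^{-3A}\sum_{i<j}|\pa_t^iw_1|.
\end{equation}
Here $C_1$ is an absolute constant. Put
\[
e_j=Z^{-1}q'(p)(\pa_t^jw_1)^2+Z(\pa_t^jw_2)^2,\qquad f_j=2\,\pa_t^jw_1\,\pa_t^jw_2.
\]
Then $|f_j|\le c(p)e_j$. Applying $\pa_t^j$ to \eqref{weq} and using \eqref{comm}, we obtain
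\begin{equation}\label{local}
\pa_te_j+\pa_yf_j\le C_0|\pa_tp_\ap|\,e_j+C\Big(e_j+s^{-6A}\sum_{i<j}e_i+|\pa_t^jR|^2\Big),
\end{equation}
where $C_0$ is again absolute.

\smallskip
\noindent\underline{\it Step 2. The weighted energy.}
Set
\[
m=C_0C_*+2A+8,\qquad m_j=m+6A(2-j),\qquad \mathcal E(t)=\sum_{j=0}^2\int_\R s^{-m_j}e_j\,dy.
\]
The number $m$ depends only on $A$. We can therefore fix $N$ with $6N\ge m+16A+4$. Then $s^{-m_j}|\pa_t^jR|^2\lesssim1$.

Multiply \eqref{local} by $s^{-m_j}$ and integrate in $y$. Differentiation of the weight contributes the integrand
\[
-m_js^{-m_j-1}\big(e_j\pa_ts+f_j\pa_ys\big).
\]
For $y>0$ this equals $-m_js^{-m_j-1}e_j$. By (b), it absorbs the first term on the right of \eqref{local}. For $y<0$ that term is $O(e_j)$, while (c) and \eqref{boot} give
\[
e_j\pa_ts+f_j\pa_ys\ge\big[(c(p_\ap)-c(p))\pa_ys-s\big]e_j\ge-Cse_j .
\]
Finally, $s^{-m_j-6A}\le s^{-m_i}$ for $i<j$. Altogether $\mathcal E'\lesssim\mathcal E+1$. Since $\mathcal E(-t_J)=0$, we conclude that
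\[
\mathcal E(t)\lesssim t+t_J\le2\tau.
\]

\noindent\underline{\it Step 3. Closing the a priori assumption.}
By \eqref{weq} and \eqref{comm},
\begin{align*}
|\pa_yw|&\lesssim|\pa_tw|+s^{-1}|w|+|R|,\\
|\pa_y\pa_tw|&\lesssim|\pa_t^2w|+s^{-1}|\pa_tw|+s^{-3A}|w|+|\pa_tR|.
\end{align*}
Since $|\pa_ys|\le2$, both $w/s$ and $\pa_tw$ have $H^1(\R)$ norm $O(\tau^{1/2})$. For large $n_0$ this improves \eqref{boot}. It also gives $|\pa_yw|\lesssim\tau^{1/2}$. So the solution exists up to time $\tau$ and satisfies \eqref{rem}. The statement on the support follows from the finite speed of propagation.
\end{proof}

\subsection{The proof of Theorem \ref{thm1}}
We first bound $W_J^\pm$ in $C^\alpha$. For $y>0$, Proposition \ref{prop-app}(a),(b) gives
\[
|W_\ap^\pm|\lesssim s^{A-1},\qquad|\nabla_{t,y}W^\pm_\ap|\lesssim s^{-1},\qquad s=t+2t_J.
\]
For two points with comparable values of $s$, interpolation bounds the H\"older quotient by $Cs^{A(1-\alpha)-1}$. For other pairs of points, the time difference is comparable to the larger value of $s$, and the first bound suffices. For $y<0$, the Lipschitz norm of $W^\pm_\ap$ is $O(\tau^2)$. Together with \eqref{rem}, this gives
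\[
\|W_J^\pm\|_{C^\alpha([0,\tau]\times\R)}\lesssim\tau^{1/2},\qquad|\nabla_{t,y}W_J^\pm|\lesssim1/t.
\]

Let $U_J^\pm$ be the smooth solutions of \eqref{euler} given by Proposition \ref{prop-lag}. The maps $(t,y)\mapsto(t,X_J^\pm)$ are uniformly bi-Lipschitz, and $\|\zeta\|_{C^\alpha}\lesssim\tau$. Hence $\|U_J^\pm-\bar U\|_{C^\alpha}\lesssim\tau^{1/2}$. We fix $n_0$ so large that this norm is at most $\eta$.

Now let $J\to\infty$. Along a subsequence, $W^\pm_J$, $X_J^\pm$ and $U_J^\pm$ converge uniformly to limits $W^\pm_\infty$, $X^\pm$ and $U^\pm$. The functions $U^\pm$ are weak solutions of \eqref{euler}. The convergence holds in every H\"older norm of exponent below $\alpha$. Since the construction can be run with a larger exponent, (ii) follows.

By Proposition \ref{prop-app}(b)--(d) and \eqref{rem}, we have $W_\infty^+(0)=W_\infty^-(0)$. This function is Lipschitz and vanishes for $y\ge0$. The two solutions have the same impedance $Z$, which is smooth outside $y=0$. So $U^+(0)=U^-(0)$, and (iii) holds.

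By Proposition \ref{prop-app}(d) and \eqref{rem}, there is $c_1>0$ such that
\[
\|(p_\infty^+-p_\infty^-)(t_n^*)\|_{L^2(y>0)}\ge c_1t_n^{A+3}-Ct_n^{A+4}>0
\]
for all large $n$. On the other hand, $U^\pm(t)$ determines $X^\pm(t,\cdot)$ through
\[
\int_{X^\pm(t,y)}^3\rho^\pm(t,x)\,dx=\int_y^3Z\,dy',
\]
and therefore determines $W_\infty^\pm(t)$. Hence $U^+(t_n^*)\ne U^-(t_n^*)$ for all large $n$. This proves (i). \qed

\section{Hydrodynamic limits of the Landau equation}\label{sec4}

The theorem of \cite{LLXZ} is stated for Euler solutions that are small in a Sobolev norm. The solutions $U_J^\pm$ are not small in this sense. We therefore prove the version that we need, using the two-Maxwellian method of that paper.

\begin{proposition}\label{prop-kin}
Let $U$ be a $C^\infty$ solution of \eqref{euler} on $[0,\tau]\times\T$ with $|U-\bar U|\le\eta_0$. For $0<\vps\le\vps(U)$ there is a smooth positive datum for which \eqref{LE} has a unique strong solution $F^\vps$ on $[0,\tau]$. It is nonnegative, and
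\[
\sup_{[0,\tau]\times\T}|\mu^{-1/2}(F^\vps-\FM_U)|_2\le C(U)\,\vps.
\]
\end{proposition}

In this section $\FM=\FM_U$. Constants may depend on $U$, but not on $\vps$.

\subsection{The coefficients}
We solve \eqref{hier} for $n=0,1,2$ in the classical way \cite{Caf}. Lemma \ref{lem-coll}(iii) gives the microscopic parts of $F_1,F_2,F_3$. The macroscopic parts of $F_1$ and $F_2$ solve the Euler equations linearized at $U$, with smooth sources and zero data. These linear symmetric hyperbolic systems have smooth solutions on $[0,\tau]$. We take the macroscopic part of $F_3$ to be zero.

The $F_n$ and all their derivatives are $O(\FM^\gamma)$ for every $\gamma<1$. Put
\[
G=F_1+\vps F_2+\vps^2F_3,\qquad F_\ap=\FM+\vps G,\qquad
\mathcal R=\frac1\vps\CC(F_\ap,F_\ap)-(\pa_t+v_1\pa_x)F_\ap.
\]
Then $\mathcal R$ and $\pa_x\mathcal R$ are $O(\vps^3\FM^{3/4})$. By Young's inequality,
\[
\vps|G|\le C\FM^{2/3}(\vps^3\FM^{3/4})^{1/3}\le\tfrac12\FM+C_2\vps^3\FM^{3/4}.
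\]
So the datum $F^\vps(0)=F_\ap(0)+C_2\vps^3\FM^{3/4}(0)$ is smooth and positive.

\subsection{The remainder}
For a function $F_R(t,x,v)$ write $F_R=\FM^{1/2}f=\mu^{1/2}h$, and set
\[
\tn{F_R}^2=\sup_{[0,\tau]}\big(\|f\|^2+\vps\|h\|^2\big)+\int_0^\tau\|h\|_D^2\,dt.
\]
The temperature of $\FM$ exceeds that of $\mu$ by at least $\eta_0$. So $(\mu/\FM)^{1/2}$ and its $v$-gradient decay like a Gaussian. In particular, each of the norms $|f|_2,|f|_*,|f|_D$ is bounded by a constant times the same norm of $h$.

\begin{lemma}\label{lem-kin}
Let $\eta_0$ be a small absolute constant and let $\vps$ be small. The linear Cauchy problem for
\[
(\pa_t+v_1\pa_x)F_R=\frac1\vps\CC_s(\FM,F_R)+\CC_s(\mu^{1/2}g_1,\mu^{1/2}g_2)+\mu^{1/2}g_0
\]
has a unique solution, and
\[
\tn{F_R}\lesssim\|h(0)\|+\|g_0\|_{L^2_{t,x,v}}+\vps^{1/2}\|\mathcal B\|_{L^2_{t,x}},\qquad \mathcal B=|g_1|_*|g_2|_D+|g_1|_D|g_2|_*,
\]
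whenever the right-hand side is finite.
\end{lemma}

\begin{proof}
The function $\mu^{-1/2}(\FM-\mu)$ has $D$-norm at most an absolute constant times $\eta_0$. We fix $\eta_0$ so small that Lemma \ref{lem-coll}(i),(ii), applied to $\mu$, gives
\[
-\big(\mu^{-1/2}\CC_s(\FM,\mu^{1/2}h),h\big)\ge\tfrac\delta4|h|_D^2-C|\FP_\mu h|_2^2.
\]
This G\aa rding inequality yields existence and uniqueness by the usual variational argument.

The projection $\FP_\mu h$ is determined by moments of $F_R$, so $|\FP_\mu h|_2\lesssim|f|_2$. Testing the equation with $\vps F_R/\mu$ gives
\begin{equation}\label{h}
\vps\frac d{dt}\|h\|^2+\frac\delta4\|h\|_D^2\lesssim\|f\|^2+\vps\|h\|^2+\vps^2\|\mathcal B\|_{L^2_x}^2+\|g_0\|^2.
\end{equation}

Next we test with $F_R/\FM$. Since $\CC_s$ is orthogonal to the collision invariants, the bilinear source is paired only with $(\FI-\FP_\FM)f$. Also $|(\pa_t+v_1\pa_x)\log\FM|\lesssim\langle v\rangle^3$. Hence
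\begin{equation}\label{f}
\frac d{dt}\|f\|^2+\frac\delta\vps\|(\FI-\FP_\FM)f\|_D^2\lesssim\|\langle v\rangle^{3/2}f\|^2+\vps\|\mathcal B\|_{L^2_x}^2+\|g_0\|^2.
\end{equation}
Split the velocities at $\langle v\rangle^4=\vps^{-1/2}$, and use the Gaussian decay of $\mu/\FM$ for the large ones. This gives
\[
\|\langle v\rangle^{3/2}f\|^2\lesssim\|f\|^2+\vps^{-1/2}\|(\FI-\FP_\FM)f\|_D^2+\vps\|h\|^2.
\]
For small $\vps$ the middle term is absorbed in \eqref{f}, whatever the size of $\nabla U$. Adding \eqref{h} and \eqref{f} and applying Gronwall's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-kin}]
The remainder $F_R=F^\vps-F_\ap$ must solve
\begin{equation}\label{FR}
(\pa_t+v_1\pa_x)F_R-\frac1\vps\CC_s(\FM,F_R)=\CC_s(G,\tilde F_R)+\frac1{2\vps}\CC_s(\tilde F_R,\tilde F_R)+\mathcal R
\end{equation}
with $\tilde F_R=F_R$ and $F_R(0)=C_2\vps^3\FM^{3/4}(0)$. We consider the map $\tilde F_R\mapsto F_R$ in the norm
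\[
\mathcal X(F_R)=\tn{F_R}+\vps\tn{\pa_xF_R}.
\]
By the definition of $\mathcal X$ and Sobolev's inequality on $\T$,
\begin{equation}\label{sob}
\sup_{t,x}|h|_2+\sup_t\|\pa_xh\|\lesssim\vps^{-3/2}\mathcal X,\qquad
\int_0^\tau\Big(\sup_x|h|_D^2+\|\pa_xh\|_D^2\Big)dt\lesssim\vps^{-2}\mathcal X^2.
\end{equation}

Apply Lemma \ref{lem-kin} and linearity to \eqref{FR} and to its $x$-derivative. The differentiated equation has the additional source $\vps^{-1}\CC_s(\pa_x\FM,F_R)$. This contributes $C\vps^{1/2}\tn{F_R}$ to $\vps\tn{\pa_xF_R}$, and is absorbed. Using \eqref{sob} for the quadratic terms, we get
\[
\mathcal X(F_R)\lesssim\vps^3+\vps^{1/2}\mathcal X(\tilde F_R)+\vps^{-2}\mathcal X(\tilde F_R)^2.
\]
By bilinearity, the same estimates apply to differences. For small $\vps$ the map is therefore a contraction on a ball of radius $C\vps^3$. Its fixed point satisfies $\sup_{t,x}|h|_2\lesssim\vps^{3/2}$. This gives a strong solution and the stated bound.

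It remains to prove nonnegativity and uniqueness. The function $g=\mu^{-1/2}F^\vps$ solves
\[
(\pa_t+v_1\pa_x)g=\vps^{-1}\Gamma_\mu(g,g).
\]
For small $\vps$, $|g-\mu^{1/2}|_2$ is at most an absolute constant times $\eta_0$. Decreasing $\eta_0$ if necessary, Lemma \ref{lem-coll}(i),(ii) gives
\begin{equation}\label{coer}
(\Gamma_\mu(g,k),k)\le-\tfrac\delta2|k|_D^2+C|k|_2^2.
\end{equation}
The operator $\Gamma_\mu(g,\cdot)$ is a differential operator. Testing the equation with $k=\min(g,0)$ therefore gives $\frac d{dt}\|k\|^2\le C\vps^{-1}\|k\|^2$. So $g\ge0$.

Let $\tilde g$ be another strong solution with the same datum, and put $k=g-\tilde g$. Then
\[
\Gamma_\mu(g,g)-\Gamma_\mu(\tilde g,\tilde g)=\Gamma_\mu(g,k)+\Gamma_\mu(k,\tilde g).
\]
By \eqref{coer} and Lemma \ref{lem-coll}(ii), $\frac d{dt}\|k\|^2\le C\vps^{-1}(1+\sup_x|\tilde g|_D^2)\|k\|^2$. The coefficient is integrable in time, so $k=0$.
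\end{proof}

\subsection{The proof of Theorem \ref{thm2}}\label{sec-last}
By Theorem \ref{thm1}(ii), there are smooth solutions $U_j^\pm$ of \eqref{euler} that converge uniformly to $U^\pm$. Since $\eta<\eta_0$, we may assume that $|U_j^\pm-\bar U|\le\eta_0$. Let $F_j^{\vps,\pm}$ be the solutions given by Proposition \ref{prop-kin}. Choose a strictly decreasing sequence $\vps_j\to0$ such that these solutions exist for $\vps\le\vps_j$, and
\[
\sup_{[0,\tau]\times\T}\big|\mu^{-1/2}\big(F_j^{\vps,\pm}-\FM_{U_j^\pm}\big)\big|_2\le\frac1j,\qquad0<\vps\le\vps_j.
\]
Put $F^{\vps,\pm}=F_j^{\vps,\pm}$ for $\vps_{j+1}<\vps\le\vps_j$. The map $U\mapsto\mu^{-1/2}\FM_U$ is continuous from $\{|U-\bar U|\le\eta_0\}$ into $L^2_v$. Hence $F^{\vps,\pm}\to\FM_{U^\pm}$ in the stated norm. By Theorem \ref{thm1}(i), the two limits agree at $t=0$ and differ at arbitrarily small positive times. \qed

\end{document}
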